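# Noise-induced chaos and unreliable spiking in the stochastic FitzHugh–Nagumo model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the excitable FitzHugh–Nagumo equations with additive white noise, near the singular Hopf bifurcation. Without noise, every solution converges to the rest state. We prove that the mixed-mode oscillations created by the noise are chaotic. Let $\varepsilon$ be the timescale separation, $\delta$ the distance to the bifurcation and $\sigma$ the noise intensity. The top Lyapunov exponent is negative for $\sigma\le c\,\varepsilon^{1/4}\delta$, and positive for $C\varepsilon^{1/4}\delta\le\sigma\le\varepsilon^{3/4}|\log\varepsilon|^{-13}$. We find its leading-order value, per unit of time spent below threshold, in both regimes and across the transition. In the first regime, two neurons receiving the same input synchronise almost surely. In the second, each of them keeps firing spikes which the other does not fire.

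## 1 Introduction

Close to its singular Hopf bifurcation, the excitable FitzHugh–Nagumo model responds to weak noise with mixed-mode oscillations: spikes alternate with random numbers of small-amplitude oscillations (SAOs). Muratov and Vanden-Eijnden [MV08] and Berglund and Landon [BL12] organised this behaviour into a phase diagram. In the description of [BL12], spikes are rare for $\sigma\ll\varepsilon^{1/4}\delta$, and follow each other without interruption for $\sigma\gg\varepsilon^{3/4}$. In between lies an intermediate regime with irregular clusters of spikes.

These results concern the law of one sample path. They do not say whether the irregular pattern is *determined by the input*. This is the question of reliability, tested experimentally by injecting the same fluctuating current into a neuron many times [BS76, MS95]. Mathematically, it is a question about the sign of the top Lyapunov exponent. The studies of Kosmidis and Pakdaman [KP03, KP06], in which these noise-induced patterns were observed, addressed exactly this point. Their simulations, and those of Goldobin and Pikovsky [GP06], indicate that noise can make the exponent of the FitzHugh–Nagumo model positive. To our knowledge this has not been proved.

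The expected mechanism is shear-induced chaos [LY08]. With white noise, it has been established for perturbed Hamiltonian systems [BG02], a model on a cylinder [ELR19], the Hopf normal form [CE23, Bax23] and a weakly damped Duffing oscillator [Bax26]. See also [BBP22] for weakly dissipative systems in higher dimension, and [BCLR24] for computer-assisted proofs. Chemnitz and Engel [CE23] ask whether shear-induced chaos can be proved for oscillators such as the van der Pol and FitzHugh–Nagumo equations.

Spikes are a serious obstacle. The invariant measure is unknown, and the system is far from conservative: one spike contracts areas by a factor $\mathrm e^{-c/\varepsilon}$. If a tangent vector took part in this contraction, it would lose the growth accumulated over a very large number of SAOs.

We prove here that for small $\varepsilon$ and $\delta/\sqrt\varepsilon\ge0$, the exponent $\lambda$ satisfies
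$$
\lambda<0\ \text{ if }\ \sigma\le c\,\varepsilon^{1/4}\delta,\qquad
\lambda>0\ \text{ if }\ C\varepsilon^{1/4}\delta\le\sigma\le\varepsilon^{3/4}|\log\varepsilon|^{-13}
$$
(Theorem 6.2). Thus, up to a logarithm at its upper end, the whole intermediate regime of [BL12] is chaotic, and its lower boundary is the threshold of reliability. The noise may act on either variable or on both. Theorems 5.1 and 6.1 give the asymptotics of $\lambda$, and Theorem 3.1 translates its sign into statements about spike trains.

During SAOs we use the rescaling of Pinsky and Wihstutz [PW88], in the manner of [BG02, Bax23]. The new work concerns the spikes. We show that a spike changes the logarithm of the length of a typical tangent vector by only a logarithmic amount, and we bound the frequency of spikes without knowing the invariant measure. The idea of excluding contracted directions through a density bound for the projective process appears, for random maps, in [BXY17].

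Section 2 introduces the model, and Section 3 relates the exponent to reliability. Section 4 estimates the stationary distribution. Weak noise is treated in Section 5, and the chaotic regime in Section 6. Section 7 lists what remains open. Two appendices contain the analysis of spikes and of SAOs.

## 2 Model

We study the system
$$
\mathrm dx_t=\frac1\varepsilon(x_t-x_t^3+y_t)\,\mathrm dt+\frac{\sigma_1}{\sqrt\varepsilon}\,\mathrm dW^1_t,\qquad
\mathrm dy_t=(a-x_t)\,\mathrm dt+\sigma_2\,\mathrm dW^2_t, \tag{2.1}
$$
where $W^1,W^2$ are independent Wiener processes and $a=1/\sqrt3+\delta$ with $\delta\ge0$. We assume $\sigma_1,\sigma_2\ge0$ and $\sigma^2=\sigma_1^2+\sigma_2^2>0$. This is the model of [BL12] without a leak term in the second equation, as in the simulations of that paper. A spike is an excursion to $\{x<0\}$.

Put $x=a+\sqrt\varepsilon X/(6a)$ and $y=a^3-a+\varepsilon Y/(6a)$, and measure time in units of $\sqrt\varepsilon$. Then $U=(X,Y)$ solves
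$$
\mathrm dX=(Y-F(X))\,\mathrm dt+\varsigma_1\mathrm dW^1,\qquad
\mathrm dY=-X\,\mathrm dt+\varsigma_2\mathrm dW^2, \tag{2.2}
$$
where
$$
F(X)=\mu X+\frac{X^2}2+\frac{\nu X^3}3,\qquad
\mu=\frac{3a^2-1}{\sqrt\varepsilon},\qquad \nu=\frac{\sqrt\varepsilon}{12a^2},\qquad \varsigma_i=\frac{6a\sigma_i}{\varepsilon^{3/4}}.
$$
We write $f=F'$ and $\varsigma^2=\varsigma_1^2+\varsigma_2^2$. For small $\delta$, we have $\varsigma/\mu\sim\sigma/(\varepsilon^{1/4}\delta)$.

The generator of (2.2) is $L=V+P+\frac12(E_1^2+E_2^2)$, where
$$
V=\Big(Y-\frac{X^2}2\Big)\partial_X-X\partial_Y,\quad
P=-\Big(\mu X+\frac{\nu X^3}3\Big)\partial_X,\quad E_1=\varsigma_1\partial_X,\quad E_2=\varsigma_2\partial_Y.
$$
Set $\mathcal D(g)=(E_1g)^2+(E_2g)^2$. As in [BE92, MV08, BL12], we use the first integral of $V$ given by
$$
Q=Z\mathrm e^{-Y}\le1,\qquad Z=1+Y-\tfrac12X^2 .
$$
A direct computation yields
$$
\begin{aligned}
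PQ&=\mathrm e^{-Y}\big(\mu X^2+\tfrac13\nu X^4\big)\ge0,\\
LQ&=PQ-\tfrac12\varsigma_1^2\mathrm e^{-Y}+\tfrac12\varsigma_2^2(Q-2\mathrm e^{-Y}),\\
\mathcal D(Q)&=\mathrm e^{-2Y}\big(\varsigma_1^2X^2+\varsigma_2^2(Z-1)^2\big).
\end{aligned}\tag{2.3}
$$
Without noise, solutions are bounded (Lemma A.1). By (2.3) and LaSalle's principle, they all converge to the origin.

Let $H=-\log Q$ where $Q>0$, and $H=\infty$ elsewhere. The level sets with $0<H<\infty$ are periodic orbits of $V$, which describe the SAOs. We denote by $T(H)$ their period, and by $\langle g\rangle(H)$ the time average of $g$ over the orbit. The parabola $\{Q=0\}$ is the separatrix.

We will use the elementary bounds
$$
\begin{aligned}
&Y\ge-2,\quad X^2\mathrm e^{-Y}+|\nabla Q|\le C &&\text{on }\{Q\ge-1\},\\
&Y\le C(1+H),\quad X^2\le 2H,\quad X^2+(Z-1)^2\le C(2+Y)^2(1-Q)&&\text{on }\{Q>0\}.
\end{aligned}\tag{2.4}
$$
Throughout, $c$ and $C$ denote positive constants that do not depend on $\mu,\nu,\varsigma_1,\varsigma_2$.

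## 3 Lyapunov exponent and reliability

Let $\varphi_{s,t}$ be the stochastic flow of (2.2), and let $M_{s,t}=D\varphi_{s,t}(U_s)$. A tangent vector $v=|v|(\cos\theta,\sin\theta)$ obeys
$$
\dot v_1=v_2-f(X)v_1,\qquad \dot v_2=-v_1. \tag{3.1}
$$
Equivalently,
$$
\dot\theta=\tfrac12f(X)\sin2\theta-1,\qquad \frac{\mathrm d}{\mathrm dt}\log|v|=q:=-f(X)\cos^2\theta .
$$
We regard $\theta$ as a point of the projective line. A hat denotes the lift of a vector field to the tangent bundle, so that $(U,v)$ has generator $\hat L=\hat V+\hat P+\frac12\sum\hat E_i^2$.

**Theorem 3.1 (General properties).** *Let $\varepsilon$ and $\mu$ be small, and $0<\varsigma\le1$.*

1. *System (2.2) has a unique invariant probability $\pi$. For the stationary solution, $\lambda=\lim_{t\to\infty} t^{-1}\log\|M_{0,t}\|$ exists and is almost surely constant. Every invariant probability $\hat\pi$ of $(U,\theta)$ satisfies $\lambda=\int q\,\mathrm d\hat\pi$.*

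*Let $(x_t,y_t)$ and $(x'_t,y'_t)$ solve (2.1) with the same noise and distinct deterministic initial conditions.*

2. *If $\lambda<0$, their distance tends to zero almost surely.*
3. *If $\lambda>0$, then for every $\tau>0$, the set of times $t$ such that*
$$
x'_t<0\qquad\text{and}\qquad x_s>\tfrac25\ \text{ for all }s\in[t-\tau,t+\tau]
$$
*almost surely has positive lower density.*

The exponent of (2.1) in the original time is $\lambda/\sqrt\varepsilon$. Part 2 follows the approach of [FGS17], and part 3 uses the persistence argument of [Ben18].

*Proof.* **1.** Lemma A.1 provides an invariant probability with moments of all orders, and Lemma A.2 verifies Hörmander's condition for $(U,\theta)$. The process $U$ is controllable. Indeed, a control in place of the noise can make $Y$ (if $\varsigma_1>0$) or $X$ (if $\varsigma_2>0$) follow any smooth path with the given initial value and velocity, and this coordinate and its velocity determine $U$. Hence $U$ is positive Harris recurrent, and Oseledets' theorem applies.

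A measure $\hat\pi$ exists because the projective line is compact, and it has a density by Hörmander's theorem. Under $\hat\pi$, the angle $\theta_0$ therefore almost surely avoids the exceptional Oseledets line, which depends only on $U_0$ and $W$. Birkhoff's theorem gives $\lambda=\int q\,\mathrm d\hat\pi$.

**2.** Choose $t$ with $\mathbb E\log\|M_{0,t}\|<0$. Since $q$ is bounded above, monotone convergence gives an $r>0$ such that
$$
\mathbb E\sup_{|u-U_0|\le r}\log\|D\varphi_{0,t}(u)\|<0 .
$$
By Birkhoff's theorem, the flow shrinks a ball of random positive radius around $U_0$ to a point. Hence some deterministic open ball shrinks with positive probability.

Any two points can be steered into this ball by a common control: wait until both are near the origin, and then steer the origin to the centre of the ball. The probability of synchronisation is thus bounded below on compact sets of pairs. The pair returns to a compact set at arbitrarily large times, since each component spends more than half of its time in a large ball. Lévy's zero–one law concludes the proof.

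**3.** Write $U'-U=r(\cos\theta,\sin\theta)$. The process $(U,r,\theta)$ solves an equation with smooth coefficients on $\{r\ge0\}$. On the invariant set $\{r=0\}$ it reduces to the projective process. Moreover,
$$
\frac{\mathrm d}{\mathrm dt}\log\Big(1+\frac1{r}\Big)=g:=\frac{\cos^2\theta}{1+r}\int_0^1f(X+ur\cos\theta)\,\mathrm du .
$$
The time averages of $|U|^4+|U'|^4$ converge. So almost surely the empirical measures are tight, $g$ is uniformly integrable for them, and each of their limit points $m$ is invariant.

Since $\log(1+1/r)\ge0$, we have $\int g\,\mathrm dm\ge0$. The part of $m$ on $\{r>0\}$ contributes $0$ to this integral, by stationarity and Birkhoff's theorem. The part on $\{r=0\}$ contributes $-\lambda\,m\{r=0\}$, by part 1. Hence $m\{r=0\}=0$. The set of limit points being compact, the pair spends a positive lower fraction of its time in some compact set disjoint from the diagonal.

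Starting from any pair of distinct points, use a control to bring the first neuron to $x=\frac12$ and hold it there. Then $(x',\,y'-y-\frac38)$ is a nonconstant solution of (2.1) without noise and with $a=\frac12$. For small $\varepsilon$, that system has a repelling equilibrium and a relaxation cycle [KS01], which is its only periodic orbit [LMP77]. The second neuron therefore spikes forever.

The solution depends continuously on the driving path. So, uniformly on compact sets off the diagonal, there is a positive probability that the stated event holds during an interval of fixed length within a bounded time. The law of large numbers for martingale differences now gives the claim. ∎

We fix a measure $\hat\pi$ from now on. If $G-\log|v|$ is a smooth compactly supported function of $(U,\theta)$, then
$$
\lambda=\int\hat LG\,\mathrm d\hat\pi. \tag{3.2}
$$

## 4 The stationary distribution

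A sequence of parameters is called *admissible* if
$$
\mu\to0,\qquad\nu\to0,\qquad 0<\varsigma\le C|\log\nu|^{-13}.
$$
All estimates below hold far enough along such a sequence. We introduce
$$
A=\min\Big\{1,\frac{\varsigma^2}\mu,\frac{\varsigma}{\sqrt\nu}\Big\},\qquad
Q_*=\mathrm e^{-H_*}=(\varsigma+\mu+\nu)^{5/6},\qquad
\Lambda=\log\frac1{\varsigma\nu},\qquad \rho=\varsigma\Lambda .
$$
The number $A$ is the value of $H$ at which noise and damping balance, capped at $1$. The definitions imply
$$
H_*\le\Lambda\le C\varsigma^{-1/13},\qquad \rho=o(Q_*),\qquad \varsigma^2=o(A),\qquad(\varsigma+\mu+\nu)A^2\le3\varsigma. \tag{4.1}
$$

Let
$$
\mathfrak p=\pi\{H\le H_*\}
$$
be the fraction of time spent in subthreshold oscillations. The other excursions are counted by their passages through the window
$$
\mathcal W=\big\{\tfrac12\le X\le2,\ |Z|\le\tfrac12,\ -C_1\rho\le Q\le C_1Q_*\big\},
$$
where $C_1$ is a large constant. Put $\mathfrak w=\pi(\mathcal W)+\exp(-\Lambda^{4/3})$. Let $\chi$ be a fixed smooth nonincreasing function of $H-H_*$, equal to $1$ for $H\le H_*$ and to $0$ for $H\ge H_*+1$.

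The following result is proved in Appendix A.

**Proposition 4.1 (Contribution of spikes).** *We have*
$$
\sup_{m\in\mathbb R}\pi\{Q\le Q_*,\,|Y-m|\le1\}\le C\mathfrak w,\qquad \pi\{Q\le Q_*\}\le C\nu^{-2}\mathfrak w, \tag{4.2}
$$
*and*
$$
\Big|\int(1-\chi)\,q\,\mathrm d\hat\pi\Big|\le C\Lambda^2\mathfrak w. \tag{4.3}
$$

By (2.4) and (4.2), the collar $\{H_*\le H\le H_*+1\}$ has mass at most $CH_*\mathfrak w$. We next compare $\mathfrak w$ with $\mathfrak p$.

**Proposition 4.2 (Moment bounds).** *For every $j\ge1$,*
$$
\int_{H\le H_*+1}\Big(1+\frac HA\Big)^j\mathrm e^{7H/10}\,\mathrm d\pi\le C_j\mathfrak p,\qquad \mathfrak w\le C_jQ_*A^j\mathfrak p. \tag{4.4}
$$
*Moreover $\mathfrak p\ge c\nu^2$, and $\mathfrak p\to1$ if $A\le\nu^\vartheta$ for some fixed $\vartheta>0$.*

*Proof.* Set $\omega(Q)=(1+(1-Q)/A)^j$ and
$$
I=\int_{H\le H_*+1}\frac{\omega\,\mathrm e^{3H/4}}{1+H}\,\mathrm d\pi,\qquad \mathfrak n=A^{-j}Q_*^{-1}\exp(-\Lambda^{4/3}).
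$$
The number $\mathfrak n$ is smaller than every power of $\nu$.

**Step 1: a balance inequality.** Choose a smooth nondecreasing function $k$ on $(-\infty,1]$, bounded by a constant, such that

- $k=0$ below $-2C_1\rho$, and $k\ge1$ above $-C_1\rho$;
- $k'\ge1/Q_*$ on $[-C_1\rho,C_1Q_*]$, and $k'(Q)\ge Q^{-7/8}$ on $[Q_*/\mathrm e,1]$.

Let $\Phi'=k\omega$. Then $\Phi(Q)$ is bounded and $L\Phi(Q)$ grows at most polynomially, so $\int L\Phi(Q)\,\mathrm d\pi=0$. By (2.3),
$$
\int\omega\big[k\,PQ+\tfrac12k'\mathcal D(Q)\big]\mathrm d\pi\le\int k\big[\varsigma^2\omega\,(\mathrm e^{-Y}+Q^-)+\tfrac12|\omega'|\mathcal D(Q)\big]\mathrm d\pi, \tag{4.5}
$$
where $Q^-=\max(-Q,0)$.

By (2.4), the right-hand integrand is at most $C\varsigma^2\omega$ on $\{Q\ge Q_*\}$. On $\{-2C_1\rho\le Q\le Q_*\}$ it is at most $C\varsigma^2A^{-j}(\mathrm e^{-Y/2}+Q^-)$. There we have $Q^-\le2C_1\rho$, and also $Q^-\le\mathrm e^{-Y/2}$ if $Y\ge C\Lambda$ and $U$ lies in the ball $\mathcal B$ of Lemma A.1. Since $\rho\Lambda\le1$ and $\pi(\mathcal B^c)\le\mathfrak w$, summing (4.2) over strips bounds the right-hand side of (4.5) by $C\varsigma^2(I+A^{-j}\mathfrak w)$.

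The left-hand integrand is nonnegative, and is at least $c\varsigma^2A^{-j}/Q_*$ on $\mathcal W$. As $Q_*\to0$, we obtain
$$
A^{-j}Q_*^{-1}\mathfrak w\le C(I+\mathfrak n). \tag{4.6}
$$
In particular, both sides of (4.5) are at most $C\varsigma^2(I+\mathfrak n)$.

**Step 2: large amplitudes.** On $\{0<Q<1\}$, let $g=\mathrm e^{-3Y}X^4(Z-1)^2(1-Q)^{-3}$. By (2.4), for $H\le H_*+1$ the left-hand integrand of (4.5) is at least
$$
c\,\omega g\,\big[\mu(1-Q)+\nu(1-Q)^2+\varsigma^2(1-Q)\mathrm e^{7H/8}\big].
$$
Given $K$, there is an $R$ such that the bracket exceeds $K\varsigma^2\mathrm e^{3H/4}$ for $H\ge RA$. Indeed, the last term suffices when $H$ is larger than some $H_1(K)$. If $RA\le H\le H_1$ with $R$ large, then $A<1$. In that case $\mu A=\varsigma^2$ or $\nu A^2=\varsigma^2$, and the first two terms suffice. Therefore
$$
\int_{RA\le H\le H_*+1}\omega\,\mathrm e^{3H/4}g\,\mathrm d\pi\le\frac CK(I+\mathfrak n).
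$$

Lemma B.1 shows that $\langle g\rangle\ge c/(1+H)$. Apply Lemma B.2 with $\psi$ equal to $\omega\mathrm e^{3H/4}\chi$ times a cut-off which rises from $0$ to $1$ on $[RA,2RA]$. It follows that $\{2RA\le H\le H_*\}$ contributes at most $(C/K+o(1))(I+\mathfrak n)$ to $I$.

**Step 3: conclusion.** The set $\{H\le2RA\}$ contributes at most $C_R\,\mathfrak p$ to $I$. The collar contributes at most $CA^{-j}Q_*^{-3/4}\mathfrak w$, which is $o(I+\mathfrak n)$ by (4.6). Taking $K$ large, we get $I\le C(\mathfrak p+\mathfrak n)$.

Now (4.2) and (4.6) give $1\le\mathfrak p+C\nu^{-2}(\mathfrak p+\mathfrak n)$. Hence $\mathfrak p\ge c\nu^2\ge\mathfrak n$, and (4.4) follows. Finally, $1-\mathfrak p\le C_j\nu^{-2}A^j$ for every $j$. ∎

## 5 The weak-noise regime

For $s\ge0$, let $\mathcal L(s)$ be the top Lyapunov exponent of the complex equation
$$
\mathrm du=\Big(-\frac12+\frac{\mathrm is^2}{24}|u|^2\Big)u\,\mathrm dt+\frac{\mathrm dW^1+\mathrm i\,\mathrm dW^2}{\sqrt2}. \tag{5.1}
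$$
Clearly $\mathcal L(0)=-\frac12$.

**Theorem 5.1 (Weak noise and crossover).** *Along an admissible sequence with $\varsigma/\mu\to s\in[0,\infty)$,*
$$
\lambda=\mu\,\mathfrak p\,\big(\mathcal L(s)+o(1)\big).
$$

*Proof.* The origin is a centre of $V$, and $T(H)=2\pi(1+H/12+O(H^2))$ by Lemma B.1. Poincaré's normal form thus provides a local coordinate $\zeta=X+\mathrm iY+O(|U|^2)$ with
$$
V\zeta=-\mathrm i\big(1-\tfrac1{24}|\zeta|^2\big)\zeta+O(|\zeta|^4).
$$
Put $w=D\zeta\,v$ and $G^\circ=\log|w|$. In a fixed neighbourhood of the origin,
$$
\hat LG^\circ=O(H+\mu+\varsigma^2),\qquad \hat E_iG^\circ=O(\varsigma). \tag{5.2}
$$

Under our assumption, $A=\varsigma^2/\mu=O(\varsigma)=O(\mu)$. Use a fixed cut-off to define a function $G$ equal to $G^\circ$ near the origin and to $\log|v|$ away from it. Then $|\hat LG|\le C\mu(1+H/A)$ on $\{Q>0\}$. By (3.2), (4.3) and (4.4),
$$
\frac{\lambda}{\mu\mathfrak p}=\int\frac{\hat LG}{\mu}\,\frac{\chi\,\mathrm d\hat\pi}{\mathfrak p}+O\Big(\frac{\Lambda^2A^2}\mu\Big).
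$$
The error tends to zero, and the integrand is uniformly integrable by (4.4).

Let $u=\zeta/\sqrt A$. By (4.4), we may pass to a subsequence along which $\varsigma_1/\varsigma$ converges and the law of $(u,\arg w)$ under $\chi\hat\pi/\mathfrak p$ converges to a probability $m$. Locally uniformly in $u$,
$$
\hat L=\mathcal R+\mu\,(L_1+o(1)).
$$
Here $\mathcal R$ generates the rotations $(u,w)\mapsto\mathrm e^{-\mathrm it}(u,w)$. The operator $L_1$ generates the tangent process of the equation with drift $-\operatorname{Re}u+\mathrm is^2|u|^2u/24$ and constant noise coefficients $\lim\varsigma_i/\varsigma$.

For test functions $\psi$, the identity $\int\hat L\psi\,\mathrm d\hat\pi=0$ gives $\int\mathcal R\psi\,\mathrm dm=0$. So $m$ is rotation invariant. For rotation-invariant $\psi$, dividing the same identity by $\mu$ gives $\int L_1\psi\,\mathrm dm=0$. Consequently $m$ is invariant for the rotational average $\bar L_1$ of $L_1$, which generates the tangent process of (5.1). Since $\log|w|$ is rotation invariant,
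$$
\frac\lambda{\mu\mathfrak p}\longrightarrow\int L_1\log|w|\,\mathrm dm=\int\bar L_1\log|w|\,\mathrm dm.
$$

For $s=0$ the last integrand equals $-\frac12$. For $s>0$, the drift of $\arg w$ under $\bar L_1$ is $\frac{s^2}{24}\big(2|u|^2+\operatorname{Re}(u^2\bar w/w)\big)$. Its Laplacian in $u$ is a nonzero constant, so Hörmander's condition holds. As in Theorem 3.1, the integral then equals $\mathcal L(s)$. ∎

## 6 The transition to chaos

When $\varsigma\gg\mu$, the growth of tangent vectors is governed by the local rate
$$
\ell(H)=\bigg[\Big(\frac{T'(H)}{T(H)}\Big)^2\Big\langle\frac{\varsigma_1^2(Z-1+X^2)^2+\varsigma_2^2X^2}{Z^2}\Big\rangle\bigg]^{1/3}. \tag{6.1}
$$
The averaged motion of $H$ has diffusion coefficient $\mathsf a=\langle\mathcal D(H)\rangle$ and drift $\mathsf b=\langle LH\rangle$, where
$$
\mathcal D(H)=\frac{\varsigma_1^2X^2+\varsigma_2^2(Z-1)^2}{Z^2},\qquad
LH=\frac{\varsigma_1^2(Z+X^2)+\varsigma_2^2}{2Z^2}-\frac{\mu X^2+\nu X^4/3}{Z}.
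$$
Let $\mathsf m$ be the probability density on $(0,\infty)$ proportional to $\mathsf a^{-1}\exp\int^H2\mathsf b/\mathsf a$. Finally, put
$$
\gamma_0=\frac{6^{1/3}\,\Gamma(1/2)}{2\,\Gamma(1/6)}\approx0.289 .
$$

**Theorem 6.1 (Chaotic regime).** *Along an admissible sequence with $\mu/\varsigma\to0$,*
$$
\lambda=(1+o(1))\,\gamma_0\,\mathfrak p\int_0^\infty\ell(H)\,\mathsf m(H)\,\mathrm dH\ \asymp\ \mathfrak p\,(\varsigma^2A)^{1/3}. \tag{6.2}
$$

*Proof.* Put $\ell_A=(\varsigma^2A)^{1/3}$.

**Step 1: reduction to the law of $H$.** Let $G$ be the function of Proposition B.3, and let $\tilde G=\log|v|+\chi\,(G-\log|v|)$. Since $\hat E_i\log|v|=0$,
$$
\hat L\tilde G=(1-\chi)q+\chi\hat LG+(G-\log|v|)L\chi+\sum_iE_i\chi\,\hat E_iG .
$$
The last two terms are $O(\Lambda)$, by Proposition B.3 and (B.3). They are supported in the collar, which has mass $O(\Lambda\mathfrak w)$. Hence (3.2), (4.3), (4.4) and (B.4) give
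$$
\lambda=\gamma_0\int\chi\ell\,\mathrm d\pi+o(\ell_A\mathfrak p)+O(\Lambda^2\mathfrak w).
$$
The spikes are negligible in this formula. Indeed, by (4.4) and (4.1),
$$
\Lambda^2\mathfrak w\le C\Lambda^2Q_*A^2\mathfrak p\le C\Lambda^2\varsigma^{5/6}A^{1/3}\mathfrak p=C\Lambda^2\varsigma^{1/6}\ell_A\mathfrak p=o(\ell_A\mathfrak p).
$$

**Step 2: the limit law.** Pass to a subsequence along which $A$, $\varsigma_1/\varsigma$, $\mu A/\varsigma^2$ and $\nu A^2/\varsigma^2$ converge. Then the functions
$$
\mathsf a(Ar)/(A\varsigma^2),\qquad \mathsf b(Ar)/\varsigma^2,\qquad \ell(Ar)/\ell_A
$$
converge locally uniformly on $[0,\infty)$. Call their limits $\mathsf a_\infty$, $\mathsf b_\infty$ and $\ell_\infty$. The first and the last are positive for $r>0$. Near $0$, we have $\mathsf a_\infty=r+O(r^{3/2})$ and $\mathsf b_\infty=\frac12+O(r^{1/2})$.

By (4.4), we may also assume that the law of $H/A$ under $\chi\pi/\mathfrak p$ converges to a probability $m$. By (B.5), $\ell/\ell_A\le C(H/A)^{1/3}\mathrm e^{7H/10}$, so (4.4) gives uniform integrability. Thus
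$$
\frac{\lambda}{\ell_A\mathfrak p}\longrightarrow\gamma_0\int\ell_\infty\,\mathrm dm .
$$

To identify $m$, take $\psi\in C_c^\infty([0,\infty))$. Invariance of $\pi$ gives
$$
\int\Big[\psi'(H/A)\frac{LH}{\varsigma^2}+\psi''(H/A)\frac{\mathcal D(H)}{2A\varsigma^2}\Big]\mathrm d\pi=0 .
$$
Split the integral smoothly at $H\asymp r_0A$. Above this level, Lemma B.2 replaces the integrand by its orbital average, with an error $o(\mathfrak p)$. Below it, the integrand and its average both equal $\frac12\psi'(0)+O(\sqrt{r_0})$. Passing to the limit and then letting $r_0\to0$, we obtain
$$
\int\big(\mathsf b_\infty\psi'+\tfrac12\mathsf a_\infty\psi''\big)\,\mathrm dm=0. \tag{6.3}
$$

Here $\psi'$ is an arbitrary element of $C_c^\infty([0,\infty))$. So on $(0,\infty)$, the measure $m$ has a density proportional to $\mathsf a_\infty^{-1}\exp\int2\mathsf b_\infty/\mathsf a_\infty$. This density is bounded near $0$, and integration by parts reduces (6.3) to $\psi'(0)\,m\{0\}=0$. Hence (6.3) determines $m$, and $m$ has no atom at $0$. In particular, $\int\ell_\infty\,\mathrm dm>0$.

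**Step 3: comparison with $\mathsf m$.** Write $\mathsf m\propto\mathsf m_0\mathrm e^{-\Psi}$, where
$$
\Psi=\int_0^H\frac{2Q\langle PQ\rangle}{\langle\mathcal D(Q)\rangle},\qquad
\mathsf m_0=\frac{\varsigma^2Q}{\langle\mathcal D(Q)\rangle}\exp\Big(-\int_1^H\frac{2Q\langle LQ-PQ\rangle}{\langle\mathcal D(Q)\rangle}\Big).
$$
By (2.3) and Lemma B.1, $\mathsf m_0\asymp1$ on $(0,1]$, and $\mathsf m_0\le C(1+H)\mathrm e^{-H}$ everywhere. The function $\Psi$ is increasing, and $\Psi\asymp(\mu H+\nu H^2)/\varsigma^2$ on $(0,1]$. Hence $\mathsf m$ is well defined, and
$$
\int_0^\infty(1+H/A)\,\mathrm e^{7H/10}\,\mathsf m\,\mathrm dH\le C .
$$
Moreover, $\int(\mathsf b\psi'+\frac12\mathsf a\psi'')\,\mathsf m\,\mathrm dH=0$ exactly. So the law of $H/A$ under $\mathsf m$ also converges to $m$, and $\ell_A^{-1}\int\ell\,\mathsf m\,\mathrm dH\to\int\ell_\infty\,\mathrm dm$.

Every subsequence has a further subsequence as above, which proves (6.2). ∎

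We can now state the main result in the original parameters.

**Theorem 6.2 (Phase diagram).** *There is an absolute constant $c_0>0$ with the following property. Assume*
$$
0<\varepsilon\le c_0,\qquad0\le\delta\le c_0\sqrt\varepsilon,\qquad0<\sigma\le\varepsilon^{3/4}|\log\varepsilon|^{-13}.
$$

1. *If $\sigma\le c_0\,\varepsilon^{1/4}\delta$, then $\lambda<0$, and any two solutions with the same input synchronise almost surely.*
2. *If $\sigma\ge c_0^{-1}\varepsilon^{1/4}\delta$, then $\lambda>0$, and spiking is unreliable in the sense of Theorem 3.1(3).*

*Proof.* Suppose that one of the two sign statements fails for arbitrarily small $c_0$. The counterexamples form an admissible sequence with $\varsigma/\mu\to0$ or with $\mu/\varsigma\to0$, respectively. This contradicts Theorem 5.1 or Theorem 6.1. The remaining assertions follow from Theorem 3.1. ∎

When $A\to0$, the limits in Step 2 are explicit. If $\mu A/\varsigma^2\to\bar\mu$ and $\nu A^2/\varsigma^2\to\bar\nu$, then
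$$
\ell_\infty(r)=(r/144)^{1/3},\qquad m(\mathrm dr)\propto\exp\big(-2\bar\mu r-\tfrac12\bar\nu r^2\big)\,\mathrm dr .
$$
For example, suppose that $\varepsilon^{1/4}\delta\ll\sigma\ll\delta$ and $\sigma^2\le\varepsilon^{1+\vartheta}\delta$ for some $\vartheta>0$. Then $\mathfrak p\to1$, and the exponent of (2.1) is
$$
\frac\lambda{\sqrt\varepsilon}\sim\frac{\gamma_0\,\Gamma(4/3)}{48^{1/6}}\Big(\frac\sigma\varepsilon\Big)^{4/3}\delta^{-1/3}.
$$

## 7 Conclusion and outlook

The curve $\sigma\asymp\varepsilon^{1/4}\delta$ was obtained in [BL12] by comparing drift and noise near the separatrix. We have shown that it also separates reliable from chaotic dynamics. The reason is a different one: on this curve the shear $A$ of a typical SAO overtakes the damping $\mu$, as it does in the Hopf normal form [Bax23]. Chaos then survives past the line $\sigma\asymp\sqrt{\varepsilon\delta}$ of [MV08], into the range $A=1$ where SAOs reach the separatrix and no local normal form applies. At $\delta=0$, arbitrarily weak noise is enough.

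Several questions are not settled here.

- We do not treat $\sigma>\varepsilon^{3/4}|\log\varepsilon|^{-13}$. We expect the logarithm to be an artefact of the proof, and $\lambda$ to be negative again for $\sigma\gg\varepsilon^{3/4}$.
- We do not show that $\mathcal L$ changes sign only once.
- Unless $A$ is polynomially small in $\varepsilon$, we bound the time fraction $\mathfrak p$ but do not compute it.
- The oscillatory case $\delta<0$, and the model with a leak term, would need a substitute for the inequality $PQ\ge0$.

## Appendix A. Dynamics during a spike

### A.1 A priori estimates

The first lemma, and the bracket computation in the second, only require $\mu,\nu$ small and $\varsigma\le1$.

**Lemma A.1.** *Solutions without noise are bounded. With noise, an invariant probability $\pi$ exists, and $\int|U|^k\mathrm d\pi\le C_k\nu^{-2k}$ for all $k$. For a large constant $C_0$, the ball $\mathcal B=\{|U|\le C_0\nu^{-2}\}$ satisfies $\pi(\mathcal B^c)\le\mathrm e^{-1/(\varsigma\nu)}$.*

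*Proof.* Let
$$
R^2=\tfrac12|U|^2-\nu^{-1}X\tanh(\nu^2Y)+2\nu^{-2}.
$$
Then $R\asymp|U|+1/\nu$, and the first two derivatives of $R$ are bounded. Furthermore,
$$
(V+P)R^2=-XF(X)-\frac{Y-F(X)}{\nu}\tanh(\nu^2Y)+\frac{\nu X^2}{\cosh^2(\nu^2Y)}\le\nu^{-3}\big(C-\nu^2|U|\big).
$$
Thus $(V+P)R\le-c/\nu$ for $|U|\ge C\nu^{-2}$. It follows that $L\mathrm e^{R/\varsigma}\le-\mathrm e^{R/\varsigma}+\mathrm e^{C/(\varsigma\nu^2)}$ everywhere. This gives the existence of $\pi$ and the bound $\int\mathrm e^{R/\varsigma}\mathrm d\pi\le\mathrm e^{C/(\varsigma\nu^2)}$, which implies the claims. ∎

We use the following quantitative form of Hörmander's theorem [KuS85, Theorem 2.17 and Corollary 3.25]. Consider an SDE in $\mathbb R^d$ whose coefficients, and their derivatives of each order, are bounded by given constants. Let $B$ range over the noise fields and their iterated brackets with the noise and drift fields, up to a fixed length. Suppose that $\sum_B(B\cdot e)^2\ge\beta|e|^2$ at the initial point, for all $e\in\mathbb R^d$ and some $\beta\in(0,1]$. Then the solution at time $1$ has a density bounded by $C\beta^{-C}$, where $C$ depends only on $d$, the length and the given constants.

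**Lemma A.2.** *The process $(U,\theta)$ satisfies Hörmander's condition everywhere. For every Borel set $S$, with Lebesgue measure $|S|$,*
$$
\hat\pi(S)\le\mathrm e^{C\Lambda}|S|+\mathrm e^{-\Lambda^2}. \tag{A.1}
$$

*Proof.* Let $B_0$ be the drift of $(U,\theta)$. Since $[\partial_Y,B_0]=\partial_X$, the field $\partial_X$ is available whichever noise term is the larger. Put
$$
B_1=[\partial_X,B_0],\qquad B_2=[\partial_X,B_1],\qquad B_3=[B_0,B_2].
$$
One computes
$$
\det(\partial_X,B_1,B_2)=-\nu\sin2\theta,\qquad\det(\partial_X,B_1,B_3)=2\nu\cos2\theta .
$$
This proves Hörmander's condition.

Now use the variable $\nu^2U$ and the time unit $\nu^4$, lift $\theta$ to $\mathbb R$, and cut off the drift outside $2\mathcal B$. All coefficients and their derivatives are then uniformly bounded, and $\beta\ge(\varsigma\nu)^C$ on $\mathcal B$. A path starting in $\mathcal B$ leaves $2\mathcal B$ within one time unit with probability at most $\mathrm e^{-c/(\varsigma\nu)}$. During that time, $\theta$ moves by a bounded amount. The density bound, the invariance of $\hat\pi$ and Lemma A.1 give (A.1). ∎

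Start $(U,\theta)$ from $\hat\pi$, and put $t_*=\exp(\Lambda^{3/2})$. Define Ornstein–Uhlenbeck processes by
$$
\mathrm d\mathsf o^i=-\mathsf o^i\,\mathrm dt+\varsigma_i\,\mathrm dW^i,\qquad \mathsf o^i_0=0 .
$$

**Lemma A.3.** *With probability at least $1-\mathrm e^{-c\Lambda^2}$, the following hold for all $0\le s\le t\le t_*$. We have $U_t\in2\mathcal B$ and $|\mathsf o^i_t|\le\rho$, and*
$$
\int_s^tq\,\mathrm du\ge\log\|M_{s,t}\|-2\Lambda^2,\qquad-\int_s^tf(X_u)\,\mathrm du\le2\Lambda^2. \tag{A.2}
$$

*Proof.* The bound on $\mathsf o^i$ is a Gaussian tail estimate on each unit interval.

Fix $s<t$. The flow $\varphi_{s,t}$ is independent of $(U_s,\theta_s)$, which has law $\hat\pi$. Condition on the flow. For any $2\times2$ matrix $M$, the unit vectors $e$ with $|Me|<\mathrm e^{-\Lambda^2}\|M\|$ form a set of measure at most $C\mathrm e^{-\Lambda^2}$. Also, since $\varphi_{s,t}$ is injective,
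$$
\big|\{u:\varphi_{s,t}(u)\in\mathcal B,\ \det D\varphi_{s,t}(u)\ge\mathrm e^{\Lambda^2}\}\big|\le|\mathcal B|\,\mathrm e^{-\Lambda^2}.
$$
Finally, $\log\det M_{s,t}=-\int_s^tf$. By (A.1) and Lemma A.1, both inequalities in (A.2) thus hold with $\Lambda^2$ in place of $2\Lambda^2$, except with probability $\mathrm e^{C\Lambda-\Lambda^2}$.

Take a union bound over a grid of mesh $\nu^4$, requiring also that $U\in\mathcal B$ at grid times. On $2\mathcal B$ the drift is $O(\nu^{-5})$ and its Jacobian is $O(\nu^{-3})$. So the path stays in $2\mathcal B$ between grid times, and the quantities in (A.2) change by $O(1)$. ∎

The first inequality in (A.2) says that the tangent vector grows almost as much as the best possible one. The second rules out long canard segments. From now on we work on the event of Lemma A.3.

### A.2 The linearised process

We consider three types of time interval:

- **Type I:** $f(X_t)\le0$ throughout.
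- **Type II:** the length is at most $C$, and $f(X_t)\ge-3$ throughout.
- **Type III:** $f(X_t)\ge f_0(t)\ge2$, where $f_0$ is nonincreasing and $\int\mathrm dt/f_0\le C\Lambda$.

**Lemma A.4.** *On an interval of any of these types, $|\int q\,\mathrm dt|\le C\Lambda^2$.*

*Proof.* For type I we have $0\le q\le-f$, and (A.2) applies. For the other types $\int q\le C$, so by (A.2) it suffices to bound $\|M_{s,t}\|$ from below.

Take the solution of (3.1) with initial value $(0,1)$. Then $r=v_1/v_2$ starts at $0$, and
$$
\dot r=1-fr+r^2,\qquad\frac{\mathrm d}{\mathrm dt}\log v_2=-r .
$$
If $f\ge-3$, then $0\le r\le1$ during a time $\frac15$. This settles type II, after subdividing the interval. For type III, $\dot r\le0$ whenever $r=2/f_0$, and this barrier is nondecreasing. Hence $r\le2/f_0$, and $\log\|M_{s,t}\|\ge-C\Lambda$. ∎

### A.3 The nonlinear equation

**Lemma A.5.** *Let $s\le t_*-C\nu^{-2}$ and $Q(U_s)\le Q_*$. There is an interval $[s,s']$, called a loop, of length between $\frac14$ and $C\nu^{-2}$, such that:*

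- *(a) during the loop, the path spends a time at most $C$ in each strip $\{|Y-m|\le1\}$;*
- *(b) $U_t\in\mathcal W$ for $s'-\frac14\le t\le s'$;*
- *(c) the loop splits into at most $C$ intervals of types I–III.*

*Proof.* The process $(\xi,\eta)=(X-\mathsf o^1,Y-\mathsf o^2)$ is continuously differentiable, and
$$
\dot\xi=\eta-F(\xi+\mathsf o^1)+\mathsf o^1+\mathsf o^2,\qquad\dot\eta=-\xi-\mathsf o^1+\mathsf o^2 .
$$
Write $\tilde Q,\tilde Z$ for the values of $Q,Z$ at $(\xi,\eta)$. By (2.4) and (4.1), $\tilde Q_s\le2Q_*$.

**Step 1: the phases of a loop.** Suppose for the moment that $\tilde Q\le3Q_*$. For $|\xi|\le1$ we then have $|\tilde Z-1|\ge\frac12$ and $\dot\xi=\tilde Z-1+o(1)$. So this strip is crossed monotonically, in a bounded time.

In a *right phase* $\xi\ge1$ we have $\dot\eta\le-\frac12$, and in a *left phase* $\xi\le-1$ we have $\dot\eta\ge\frac12$. Each phase therefore lasts at most $C\nu^{-2}$, and right and left phases alternate. We stop a time $\frac14$ after the end of the first complete right phase. The loop contains a bounded number of phases, which gives (a).

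Where $\tilde Q>0$, the identity $VQ=0$ and (2.4) imply
$$
|\mathrm d\tilde Q/\mathrm dt|\le C(\rho+\mu+\nu)\,\mathrm e^{-\eta/2}.
$$
By (a), the positive part of $\tilde Q$ increases by at most $C(\rho+\mu+\nu)=o(Q_*)$. So $\tilde Q$ never reaches $3Q_*$ during the loop, which justifies the assumption.

**Step 2: return to the window.** Let $B=\tilde Z+10\rho(\xi^2+3)$. For $\xi\ge\frac12$ we have $F(\xi+\mathsf o^1)\ge\xi^2/2-\rho\xi$, and thus $\dot\xi\le\tilde Z-1+\rho(\xi+2)$. Where $B=0$, this gives $-\dot\xi\ge1+27\rho$ and
$$
\dot B=\dot\eta-(1-20\rho)\xi\dot\xi\ge\xi\big[(1-20\rho)(1+27\rho)-1\big]-2\rho>0 .
$$
A complete right phase begins with $\tilde Z\ge\frac32$. Hence $B>0$ for as long as $\xi\ge\frac12$.

At the end of the phase, $\xi=1$ and $\eta\le0$, so $-40\rho\le\tilde Z\le3Q_*$. During the next time $\frac14$, the path follows the parabola $\{Z=0\}$ with $\dot\xi=-1+o(1)$, while $-C\rho\le\tilde Q\le3Q_*$. This proves (b) for $C_1$ large.

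**Step 3: decomposition.** Crossings of the strip are of type II. We treat right and left phases together. In a right phase, put $(\xi',\eta')=(\xi,\eta)$ and $F_*=F$. In a left phase, let $X_*\sim-1/\nu$ be the smaller zero of $f$, and put
$$
\xi'=X_*-\xi,\qquad\eta'=F(X_*)-\eta,\qquad F_*(u)=F(X_*)-F(X_*-u)=\tfrac12\sqrt{1-4\mu\nu}\,u^2+\tfrac13\nu u^3 .
$$
In both cases $|\eta'|\le C\nu^{-2}$, and for some $X'=\xi'+O(\rho)$,
$$
\dot\xi'=\eta'-F_*(X')+O(\rho),\qquad\dot\eta'\le-\tfrac12\max(1,\xi'),\qquad f(X)=F_*'(X').
$$
Within the phase, $f\le0$ when $\xi'\le-1$, and $f\ge-3$ when $\xi'\ge-2$.

Choose $c_2$ small and then $C_2$ large. Since $\eta'$ decreases, the phase consists of at most three parts.

*(i) The part with $\eta'\ge C_2$.* In the band $-2\le\xi'\le c_2\sqrt{\eta'}$ we have $F_*(X')\le C(1+\xi'^2)$, so that $\dot\xi'\ge\eta'/2\ge1+\xi'^2$. The band is thus crossed at most once, upwards, and in a bounded time. The interval before the crossing is of type I, and the crossing is of type II. After it, $f\ge f_0:=\frac14c_2\sqrt{\eta'}\ge2$ and $\dot\eta'\le-\frac12c_2\sqrt{\eta'}$. Therefore
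$$
\int\frac{\mathrm dt}{f_0}\le C\int_{C_2}^{C\nu^{-2}}\frac{\mathrm d\eta'}{\eta'}\le C\Lambda,
$$
and this last interval is of type III.

*(ii) The part with $|\eta'|\le C_2$.* It has bounded length, and $|\dot\xi'|\le C$ for $-2\le\xi'\le-1$. So the segment $[-2,-1]$ is crossed a bounded number of times. This gives a bounded number of intervals of types I and II.

*(iii) The part with $\eta'\le-C_2$.* For $\xi'\ge-2$ we have $\dot\xi'\le-1-\xi'^2/4$. This part is therefore an interval of type II, possibly followed by one of type I. ∎

*Proof of Proposition 4.1.* Let $g$ be one of the three functions
$$
\mathbf 1_{\{Q\le Q_*,\,|Y-m|\le1\}},\qquad\mathbf 1_{\{Q\le Q_*\}},\qquad(1-\chi)q .
$$
Each vanishes on $\{Q>Q_*\}$. We claim that its integral over a loop is bounded in absolute value by $K_g=C$, $C\nu^{-2}$ and $C\Lambda^2$, respectively.

The first two bounds are part of Lemma A.5. For the third, Lemmas A.4 and A.5(c) give $|\int q|\le C\Lambda^2$. By (2.4) and Lemma A.5(a), a loop spends a time $O(H_*)$ in the support of $\chi$, where $q=O(H_*)$. So $|\int\chi q|\le C\Lambda^2$ as well.

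Construct loops successively, starting each at the first time, from the end of the previous one on, at which $Q\le Q_*$. By Lemma A.5(b), their number is at most $4\int_0^{t_*}\mathbf 1_{\mathcal W}(U_t)\,\mathrm dt$. Hence, on the event of Lemma A.3,
$$
\Big|\int_0^{t_*}g\,\mathrm dt\Big|\le4K_g\int_0^{t_*}\mathbf 1_{\mathcal W}(U_t)\,\mathrm dt+C\nu^{-5},
$$
where the last term covers the final time $C\nu^{-2}$.

Divide by $t_*$ and take expectations. On the complementary event, use the Cauchy–Schwarz inequality and Lemma A.1. This gives $|\int g\,\mathrm d\hat\pi|\le4K_g\pi(\mathcal W)+\exp(-\Lambda^{4/3})$, as required. ∎

## Appendix B. Dynamics during an SAO

### B.1 Action–angle variables

On $\{Q>0\}$ we use the coordinates $(X,z)\in\mathbb R^2$, where $z=\log Z$. In these coordinates $V$ is Hamiltonian:
$$
H=\tfrac12X^2+\mathrm e^z-1-z,\qquad V=(\mathrm e^z-1)\partial_X-X\partial_z .
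$$
Write $g=O^*(k)$ if $|g|\le C(1+H)^Ck$. A smooth function $g$ on $\{0<H<\infty\}$ is called *tame* if $H^{|\gamma|/2}\partial^\gamma_{X,z}g=O^*(1)$ for every multi-index $\gamma$, uniformly in the parameters. A vector field is tame if it equals $\sqrt H(g_1\partial_X+g_2\partial_z)$ with $g_1,g_2$ tame. Tame functions form an algebra, which tame fields preserve. We write $g\approx k$ if $g/k$ and $k/g$ are both tame.

**Lemma B.1.**

1. *$T$ is smooth on $[0,\infty)$, with $T(0)=2\pi$ and $T'(0)=\pi/6$. Moreover $T'\ge c/(1+H)$, $T\le C\sqrt{1+H}$, and $T\approx T'\approx1$.*
2. *There are coordinates $\phi\in\mathbb R/\mathbb Z$ and $h=\log H$ in which $V=T^{-1}\partial_\phi$. The fields $\partial_\phi,\partial_h$ form a basis of the tame fields over the tame functions.*
3. *During one period, each orbit spends a time at least $c$ in a region where $Y\le C$ and where $X^2$, $(Z-1)^2$ and $(Z-1+X^2)^2$ all exceed $c(1-Q)$.*

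*Proof.* We compute the Laplace transform of $T$, following Rothe [Rot85]. By Binet's formula for $\Gamma$,
$$
\int_0^\infty T(H)\mathrm e^{-bH}\mathrm dH=\iint\mathrm e^{-bH}\mathrm dX\,\mathrm dz=\sqrt{\frac{2\pi}b}\,\frac{\mathrm e^b\,\Gamma(b)}{b^b}=\frac{2\pi}b\exp\int_0^\infty J(t)\mathrm e^{-bt}\,\mathrm dt,
$$
where $J(t)=\sum_{k\ge1}2/(t^2+4\pi^2k^2)$. Hence
$$
T(0)=2\pi,\qquad T'=2\pi\sum_{n\ge1}\frac{J^{*n}}{n!}\ge2\pi J .
$$
We have $J(0)=\frac1{12}$ and $J(t)\ge c/(1+t)$. Since $T$ is increasing, the choice $b=1/H$ gives the upper bound on $T$.

In the coordinates $(X,z)$, we have $|\nabla H|^2\ge cH/(1+H)$. So $V$ and $N=H\nabla H/|\nabla H|^2$ form a basis of the tame fields. Since $NH=H$ and $VH=0$, we have $[N,V]=gV$ with $g$ tame.

Let $\tau\in[0,T]$ be the time along $V$ measured from the half-line $\{z=0,X>0\}$. This half-line is an integral curve of $N$, so $N^k\tau=0$ where $\tau=0$. By induction, $VN^k\tau=(N-g)^k1$, which is tame. Integrating along orbits shows that all derivatives of $\tau$ along $V$ and $N$ are $O^*(1)$.

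Evaluating at $\tau=T$, we see that $T$ is tame. Together with the bounds above, this completes part 1. For part 2, take $\phi=\tau/T$. Then $\partial_\phi=TV$ and $\partial_h=N-(N\phi)TV$, with $N\phi$ tame.

Part 3 holds for small $H$ because the orbits are almost circles. It holds for large $H$ because they follow the arc $\{Z=0,\ \frac14\le X\le\frac12\}$. For the remaining values, it follows by compactness. ∎

In the coordinates $(X,z)$, the noise fields are $E_1=\varsigma_1(\partial_X-XZ^{-1}\partial_z)$ and $E_2=\varsigma_2Z^{-1}\partial_z$. Here $Z^{-1}=\mathrm e^H\mathrm e^{-Y}$, and $\mathrm e^{-Y}$ is tame. Define
$$
n=\frac{\varsigma\,\mathrm e^H}{\sqrt H},\qquad n'=(\mu+\nu H)\,\mathrm e^H. \tag{B.1}
$$
Then
$$
E_i/n,\quad P/n',\quad\partial_h\log n,\quad\partial_h\log n'\qquad\text{are tame.} \tag{B.2}
$$
Since $\varsigma^2=o(A)$ and $(\varsigma+\mu+\nu)\mathrm e^{H_*}=\mathrm e^{-H_*/5}$, we have for all fixed $r_0>0$ and $C$
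$$
\sup_{r_0A\le H\le H_*+1}(1+H)^C(n^2+n')\longrightarrow0. \tag{B.3}
$$

### B.2 Averaging

**Lemma B.2.** *Fix $r_0>0$. Let $\psi(H)$ be smooth and supported in $[r_0A,H_*+1]$, and let $g$ be tame on the support of $\psi$. Then for every fixed $C$,*
$$
\Big|\int\psi\,(g-\langle g\rangle)\,\mathrm d\pi\Big|\le o(1)\int\frac{|\psi|+|\partial_h\psi|+|\partial_h^2\psi|}{(1+H)^C}\,\mathrm d\pi .
$$

*Proof.* The function $u=T\int_0^\phi(g-\langle g\rangle)\,\mathrm d\phi$ is tame, and $Vu=g-\langle g\rangle$. By (B.2),
$$
L(\psi u)=\psi\,(g-\langle g\rangle)+O^*\big((n^2+n')(|\psi|+|\partial_h\psi|+|\partial_h^2\psi|)\big).
$$
Integrate against $\pi$ and use (B.3). ∎

### B.3 Construction of the test function

The model for the tangent dynamics is the nilpotent system $\mathrm d\alpha=\beta\,\mathrm dt$, $\mathrm d\beta=\alpha\,\mathrm dW$, with generator
$$
L_0=\beta\partial_\alpha+\tfrac12(\alpha\partial_\beta)^2 .
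$$
Its top Lyapunov exponent is $\gamma_0$ [AX90]. The induced diffusion on the projective line is hypoelliptic and has a unique invariant probability [PW88]. The Fredholm alternative thus gives a smooth function $G_0$ on $\mathbb R^2\setminus\{0\}$ such that
$$
L_0G_0=\gamma_0,\qquad G_0(t\alpha,t\beta)=G_0(\alpha,\beta)+\log|t| .
$$
All iterated derivatives of $G_0$ along linear vector fields are bounded, since they are homogeneous of degree zero.

**Proposition B.3.** *Assume $\mu/\varsigma\to0$, and let $\ell_A=(\varsigma^2A)^{1/3}$. On $\{H\le H_*+1\}$ there is a function $G$, with $G-\log|v|$ a smooth function of $(U,\theta)$, such that*
$$
|\hat LG-\gamma_0\ell|\le o(\ell_A)\,(1+H/A)^2\,\mathrm e^{7H/10}. \tag{B.4}
$$
*On the collar, $G-\log|v|=O(\Lambda)$ and $\hat E_iG=O(1)$.*

*Proof.* **Step 1: rescaling of tangent vectors.** Define
$$
S=-\partial_h(1/T)=\frac{HT'}{T^2},\qquad d_i=\partial_\phi(E_ih)=\frac TH\,VE_iH,\qquad\bar d^{\,2}=\langle d_1^2+d_2^2\rangle .
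$$
One computes $VE_1H=\varsigma_1(Z-1+X^2)/Z$ and $VE_2H=-\varsigma_2X/Z$. Lemma B.1 and (B.2) then give $S\approx H$ and $\bar d\approx n$.

Put $\kappa=(\bar d^{\,2}/S)^{1/3}$. By (6.1),
$$
\ell=S\kappa=\frac{\bar d^{\,2}}{\kappa^2}\approx(\varsigma^2H\mathrm e^{2H})^{1/3},\qquad\kappa\approx\Big(\frac{\varsigma\mathrm e^H}H\Big)^{2/3}. \tag{B.5}
$$
We first work on $\{\varsigma\le H\le H_*+1\}$, where $\kappa=O^*(1)$. As coordinates for $v$ we take $\alpha=\mathrm d\phi(v)$ and $\beta=-\mathrm dh(v)/\kappa$. A field $E=E^\phi\partial_\phi+E^h\partial_h$ then lifts to
$$
\hat E=-\frac{\partial_\phi E^h}{\kappa}\,\alpha\partial_\beta+\Big[E+(\alpha\,\partial_\phi E^\phi-\kappa\beta\,\partial_hE^\phi)\partial_\alpha+(\partial_hE^h-E^h\partial_h\log\kappa)\,\beta\partial_\beta\Big].
$$
For $E=E_i$, the coefficients in the bracket and all their derivatives are $O^*(n)$. For $E=P$, they are $O^*(n')$. For $E=V$, we get $\hat V=T^{-1}\partial_\phi+\ell\,\beta\partial_\alpha$. Consequently,
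$$
\hat LG_0=\gamma_0\ell+\frac{d_1^2+d_2^2-\bar d^{\,2}}{2\kappa^2}\,(\alpha\partial_\beta)^2G_0+O^*\Big(\frac{n^2+n'}\kappa\Big).
$$

**Step 2: removal of the oscillating term.** Let
$$
G_1=-\frac{T}{2\kappa^2}\Big(\int_0^\phi(d_1^2+d_2^2-\bar d^{\,2})\,\mathrm d\phi\Big)(\alpha\partial_\beta)^2G_0 .
$$
This function and its derivatives are $O^*(\ell)$. Hence
$$
\hat LG_1=T^{-1}\partial_\phi G_1+O^*\big(\ell\,(\ell+n'/\kappa)\big).
$$
Since $n^2/\kappa\approx\ell\kappa$ and $\ell=O^*(\kappa)$, we obtain
$$
\hat L(G_0+G_1)=\gamma_0\ell+O^*(\ell\kappa+n'/\kappa). \tag{B.6}
$$

**Step 3: size of the errors.** Our assumption gives
$$
\varsigma/A=\max\{\varsigma,\mu/\varsigma,\sqrt\nu\}\to0,\qquad\text{so that}\qquad\varsigma=\ell_A(\varsigma/A)^{1/3}=o(\ell_A).
$$
For $\varsigma\le H\le1$, we have $\ell\kappa\le C\varsigma^{4/3}H^{-1/3}\le C\varsigma$. For $1\le H\le H_*+1$, we have $\kappa=O^*(\mathrm e^{-2H_*/15})$. In both ranges, (B.5) shows that the first error in (B.6) is of the size allowed in (B.4).

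For the second error, use $\mu+\nu H\le(\varsigma^2/A)(1+H/A)$. This gives
$$
n'/\kappa=O^*\big(\ell_A\,(\varsigma/A)^{2/3}(1+H/A)^{5/3}\mathrm e^{H/3}\big),
$$
which is also of the allowed size.

**Step 4: the origin.** Set $G=G_0+G_1+\frac12\log\varsigma$ for $H\ge2\varsigma$. Set $G=G^\circ$ for $H\le\varsigma$, with $G^\circ$ as in (5.2). In between, interpolate with a smooth cut-off in $H/\varsigma$.

In the transition region, $\kappa\asymp1$ and $|v|\asymp\sqrt\varsigma\,|(\alpha,\beta)|$, so the two functions differ by $O(1)$. Their derivatives along $\hat E_i$ are $O(\sqrt\varsigma)$. The cut-off is annihilated by $V$, and $n^2+n'=O(\varsigma)$ in this region. Together with (5.2) and (B.6), this gives $\hat LG=O(\varsigma)$ on $\{H\le2\varsigma\}$. There $\ell=O(\varsigma)$ as well, which completes the proof of (B.4).

On the collar, $|(\alpha,\beta)|/|v|$ lies between $\varsigma^C$ and $\varsigma^{-C}$, and $\hat E_iG=O^*(\sqrt\ell)=o(1)$. This proves the last assertion. ∎
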